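# Generic loss of smoothness for the three-dimensional Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Yudovich's conjecture on generic loss of smoothness for the three-dimensional Euler equations in every smooth bounded domain, with or without rotation. For a dense $G_\delta$ set of data in $H^s$, $s>5/2$, the solution blows up or its norm is not $O(t^{1/6})$. We also obtain a polynomial rate in $W^{s,p}$ and unboundedness in $C^{k,\alpha}$. No solution is Lyapunov stable in any of these spaces. On $\mathbb T^3$ we prove generic unboundedness in the little Hölder space $c^{1,\alpha}$ for every $0<\alpha<1$. The proofs apply Constantin's Lagrangian form of the Taylor–Proudman theorem at small scales.

## 1. Introduction

Let $D\subset\mathbb R^3$ be a bounded domain with $C^\infty$ boundary, or let $D=\mathbb T^3$. Fix $\Omega\in\mathbb R^3$ and consider
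$$\partial_tu+u\cdot\nabla u+2\Omega\times u+\nabla P=0,\qquad \operatorname{div}u=0,\qquad u\cdot n|_{\partial D}=0. \tag{1.1}$$
The case $\Omega=0$ is the usual Euler system.

Yudovich conjectured that there is a "substantial set" of ideal flows whose vorticity gradients grow without bound, dense enough to contain arbitrarily small perturbations of every steady flow. See [Y, MSY] and the survey [DE].

### Previous results

In two dimensions, Koch [K] showed that unbounded Lagrangian deformation implies instability in Hölder norms. Drivas, Elgindi and Jeong [DEJ] proved generic growth near a large class of stable steady states. The strongest genericity result is due to Alazard and Said [AS]. They proved that the vorticity is generically unbounded in $W^{1,p}(\mathbb T^2)$, $p>2$, and in $H^s$, $s>1$, on $\mathbb T^2$ and $\mathbb R^2$. They state no rate, and they indicate an extension to bounded planar domains. Their proof shows that every nonzero solution in their class has unbounded deformation. That statement fails in a three-dimensional ball, as rigid rotation shows.

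In three dimensions, infinite-time growth is known in special classes, such as flows independent of one coordinate and axisymmetric flows [Y, DE, KPY]. Blow-up is known for particular $C^{1,\alpha}$ data [E] and particular smooth data [CH, O, ABC]. Norm inflation is known in borderline spaces, where the equation is ill posed [BL]. To my knowledge, it was not known for any bounded three-dimensional domain, or for $\mathbb T^3$, that data with unbounded orbits are dense in a well-posedness class.

### Results

Throughout, $2\le p\le\infty$ and $s>1+3/p$. We write $\|\cdot\|_{s,p}$ for the norm of the Sobolev–Slobodeckij space $W^{s,p}(D)$. For $p=\infty$ we take $s\notin\mathbb N$ and mean the Hölder space $C^s(\overline D)$.

A field is *admissible* if it is divergence free and tangent to $\partial D$. Let $\mathcal X$ be the space of admissible fields in $W^{s,p}$, and let $\mathcal X_0$ be the closure of the smooth ones. A *global solution* is a solution of (1.1) in $L^\infty_{\rm loc}([0,\infty);\mathcal X)\cap C([0,\infty);C^1(\overline D))$.

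**Theorem 1.** *Let $D\subset\mathbb R^3$ be any smooth bounded domain, and let $\Omega\in\mathbb R^3$. Suppose that*
$$0\le\gamma<\frac{2s-1}{6s+8}\ \ (p=2),\qquad 0\le\gamma<\frac{2s-1}{6p(s+1)}\ \ (2<p<\infty),\qquad \gamma=0\ \ (p=\infty).$$

*(a) Let $u$ be any global solution and let $\delta,M>0$. There is a smooth admissible $w$ with $\|w\|_{s,p}\le\delta$ such that either $u(0)+w$ generates no global solution, or its solution $\tilde u$ satisfies*
$$\|\tilde u(t)-u(t)\|_{s,p}>M(1+t)^\gamma\quad\text{for some }t\ge0 .$$

*(b) The data that generate a global solution with $\sup_{t\ge0}(1+t)^{-\gamma}\|u(t)\|_{s,p}<\infty$ form a meagre $F_\sigma$ set, both in $\mathcal X$ and in $\mathcal X_0$.*

For $p=2$, the value $\gamma=1/6$ is allowed for every $s>5/2$.

For $3<p<\infty$ the equation is locally well posed in $W^{2,p}$, and this norm is unbounded if the lifespan $T_*$ is finite [BB]. Moreover $\|u\|_{2,p}\le C(\|\nabla\operatorname{curl}u\|_{L^p}+\|u\|_{L^2})$, and energy is conserved. So Theorem 1 gives the conjecture in terms of the vorticity gradient itself.

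**Corollary.** *Let $D\subset\mathbb R^3$ be smooth and bounded, and let $3<p<\infty$. For a dense $G_\delta$ set of admissible data in $W^{2,p}$,*
$$\sup_{0\le t<T_*}(1+t)^{-\gamma}\|\nabla\operatorname{curl}u(t)\|_{L^p}=\infty\qquad\text{for every }\gamma<\tfrac1{6p}.$$

A second argument needs no boundary.

**Theorem 2.** *Let $D=\mathbb T^3$, $\Omega\in\mathbb R^3$ and $0<\alpha<1$. In the closure $c^{1,\alpha}$ of the smooth divergence-free fields in $C^{1,\alpha}$, the data that generate a global solution bounded in $C^{1,\alpha}$ form a meagre $F_\sigma$ set.*

These theorems do not decide between blow-up and infinite-time growth. We do not treat genericity in the $C^\infty$ topology, or higher regularity on $\mathbb T^3$.

### The idea

Let $X(t,a)$ be the flow of $u$, and let $B=\operatorname{curl}u+2\Omega$ be the total vorticity. Cauchy's formula states that
$$B(t,X(t,a))=\nabla X(t,a)\,B_0(a). \tag{1.2}$$
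Constantin [C] read (1.2) as a nonlinear Taylor–Proudman theorem: the derivative of the displacement along the dominant vorticity is controlled by the remaining, relative, vorticity.

We apply this to a small-scale perturbation of an arbitrary flow, with the local value of $B$ as the rotation axis. Every container has a boundary point where this axis is tangent to the wall. There the normal vorticity of the perturbation is frozen on the wall, so its wall velocity cannot die out. An identity of Rellich–Morawetz type (Lemma 8), valid for arbitrary time-dependent strain, converts this wall velocity into growth of enstrophy. On the torus we insert Taylor columns at all small scales, and use Constantin's observation to average along them.

The use of Baire's theorem follows [H, DEJ, AS]. Lemma 5 is a version of the short-wave method of [FV, LH] and a three-dimensional counterpart of Koch's argument.

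## 2. Preliminaries

Fix an integer $m>s$. Put $\Delta_hf=f(\cdot+h)-f$, and $U_h=\{x: x+jh\in U,\ 0\le j\le m\}$ for an open set $U$. We use the embedding $W^{s,p}\subset C^{1,\alpha}$ for some $\alpha>0$, and the standard inequalities
$$\|\Delta_h^mf\|_{L^p(D_h)}\le C|h|^\sigma\|f\|_{\sigma,p}\qquad(\sigma=s-1,\ s), \tag{2.1}$$
$$\|f(\cdot/r)\|_{W^{s,p}(\mathbb R^3)}\le Cr^{3/p-s}\|f\|_{W^{m,p}(\mathbb R^3)}\qquad(0<r\le1). \tag{2.2}$$
Two solutions satisfy the energy estimate
$$\|\tilde u(t)-u(t)\|_{L^2}\le\|\tilde u(0)-u(0)\|_{L^2}\exp\int_0^t\|\nabla u\|_{L^\infty}. \tag{2.3}$$
Matrices carry the operator norm, and dot products of complex vectors are bilinear. If $\det G=1$, then
$$Gx\times Gy=G^{-T}(x\times y),\qquad \operatorname{curl}\big[G^Tf(Gy)\big]=G^{-1}(\operatorname{curl}f)(Gy),\qquad |G|\le|G^{-1}|^2. \tag{2.4}$$

Set $\Gamma(t)=(1+t)^\gamma$. Let $E_M$ be the set of data with a global solution obeying $\|u(t)\|_{s,p}\le M\Gamma(t)$ for all $t\ge0$.

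**Lemma 3.** *If $u_0^n\in E_M$ and $u_0^n\to u_0$ in $L^2$, then $u_0\in E_M$, and the solutions converge in $C([0,T];C^1)$ for every $T$.*

*Proof.* By (2.3) the solutions are Cauchy in $C([0,T];L^2)$. By interpolation with the $C^{1,\alpha}$ bound they are Cauchy in $C([0,T];C^1)$. The limit solves (1.1), and the norm is lower semicontinuous. ∎

The negation of Theorem 1(a) is the following hypothesis.

> **(H)** $u$ is a global solution with datum $u_0$. For every smooth admissible $w$ with $\|w\|_{s,p}\le\delta$, the datum $u_0+w$ generates a global solution $\tilde u$ with $\|\tilde u(t)-u(t)\|_{s,p}\le M\Gamma(t)$ for all $t\ge0$.

Each $E_M$ is closed by Lemma 3. If it contains a ball of $\mathcal X$ or $\mathcal X_0$, then (H) holds at the centre, with $2M$ in place of $M$. The set in (b) is $\bigcup_{M\in\mathbb N}E_M$, so (a) implies (b). To prove Theorem 1 it remains to show that (H) is impossible.

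## 3. The tangent problem along a particle

Assume (H). In this section $D$ may also be $\mathbb T^3$.

Fix $a\in\overline D$ and use positively oriented Euclidean coordinates centred at $a$. If $a\in\partial D$, let $e_3$ be the inner normal and put $\mathbb H=\{y_3>0\}$. Otherwise put $\mathbb H=\mathbb R^3$. Define
$$x(t)=X(t,a),\quad F(t)=\nabla X(t,a),\quad S(t)=\nabla u(t,x(t)),\quad g=F^TF,\quad b=B_0(a).$$
Then $\dot F=SF$, $F(0)=I$ and $\det F=1$.

**Proposition 4.** *Let $A\in C_c^\infty(\mathbb R^3;\mathbb C^3)$ vanish on $\partial\mathbb H$. There is a weakly continuous family $v(t)\in L^2(\mathbb R^3)$, $t\ge0$, divergence free in $\mathbb R^3$ and supported in $\overline{\mathbb H}$, with the following properties. For $t\le T$ we have $\|v(t)\|_{L^2}\le C_T\|\operatorname{curl}A\|_{L^2}$, with $C_T$ independent of $A$. In $\mathbb H$, the field $\zeta=\operatorname{curl}(gv)$ satisfies*
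$$\zeta(t)=\operatorname{curl}\operatorname{curl}A+b\cdot\nabla\int_0^tv(t')\,dt'. \tag{3.1}$$
*For all $t\ge0$ and $h\in\mathbb R^3$,*
$$\begin{aligned}\|\Delta_h^mFv\|_{L^p(\mathbb H_h)}&\le C\|A\|_{W^{m+1,p}}\,\Gamma\,|Fh|^s,\\ \|\Delta_h^mF\zeta\|_{L^p(\mathbb H_h)}&\le C\|A\|_{W^{m+1,p}}\,\Gamma\,|Fh|^{s-1}.\end{aligned} \tag{3.2}$$
*The constant $C$ depends only on $D,s,p,m$ and $M/\delta$.*

Equation (3.1) is the linearized form of Constantin's relation. The change of vorticity is the derivative of the displacement along the axis $b$.

*Proof.* The conclusions are stable under linear combinations, so we may assume that $A$ is real and nonzero.

If $a\in\partial D$, let $\Theta$ be a local diffeomorphism that maps $D$ to $\mathbb H$ near $0$, with $\Theta(0)=0$ and $\nabla\Theta(0)=I$. Otherwise let $\Theta=\mathrm{id}$. Put
$$A_r(y)=A(\Theta(ry)/r),\qquad w_r(x)=\varepsilon(\operatorname{curl}A_r)(x/r),\qquad \varepsilon=c\,r^{s-3/p}.$$
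Then $A_r\to A$ in $C_c^\infty$ as $r\to0$. The field $w_r$ is the curl of a field that vanishes on $\partial D$, so it is admissible. Choose $c=\delta/(C_0\|A\|_{W^{m+1,p}})$ with $C_0$ large. By (2.2), $\|w_r\|_{s,p}\le\delta$ for small $r$.

Let $u^r$ be the solution with datum $u_0+w_r$. Define $v_r$ by
$$(u^r-u)(t,x(t)+rF(t)y)=\varepsilon F(t)v_r(t,y),$$
and extend it by zero outside the rescaled domain. It is divergence free in $\mathbb R^3$. (On $\mathbb T^3$, restrict to a period cell centred at $x(t)$; then $v_r$ is divergence free on any fixed ball for small $r$.)

The rescaled domains converge locally to $\mathbb H$, uniformly for $t\le T$, because $X(t,\cdot)$ is a $C^1$ diffeomorphism of $\overline D$. By (2.3), $\|v_r(t)\|_{L^2}\le C_T\|\operatorname{curl}A_r\|_{L^2}$.

By (1.2) and (2.4), for every vector $v$,
$$F^T\big[(S-S^T)Fv+2\Omega\times Fv\big]=F^T(Fb\times Fv)=b\times v.$$
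Subtract the equations for $u^r$ and $u$, change variables, and multiply by $F^T/\varepsilon$. This gives
$$\partial_t(gv_r)+b\times v_r+\nabla q_r=-\Big(\sigma_r+\frac\varepsilon rv_r\Big)\cdot\nabla(gv_r)-F^T\big[\nabla u(t,x+rFy)-S\big]Fv_r,$$
where
$$\sigma_r=(rF)^{-1}\big[u(t,x+rFy)-u(t,x)-rSFy\big].$$
The field $\sigma_r$ is divergence free and tends to zero locally uniformly. Also $\varepsilon/r\to0$, since $s>1+3/p$. Write the transport term in divergence form and use the $L^2$ bound. The right side, tested against any field in $C_c^\infty(\mathbb H)$, then tends to zero uniformly for $t\le T$.

Consequently $\zeta_r=\operatorname{curl}(gv_r)$ is equicontinuous in time with values in $\mathcal D'(\mathbb H)$. A subsequence converges for every $t$.

A divergence-free field $v\in L^2(\mathbb R^3)$ supported in $\overline{\mathbb H}$ is determined by $\operatorname{curl}(gv)|_{\mathbb H}$. Indeed, if $gv$ is a gradient in $\mathbb H$, then $\int gv\cdot v=0$. Hence $v_r(t)$ converges weakly for every $t$, and its limit $v(t)$ is weakly continuous. Since $\operatorname{curl}(b\times v)=-b\cdot\nabla v$, we obtain (3.1).

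Finally, $F\zeta_r=(r/\varepsilon)\operatorname{curl}(u^r-u)(t,x+rFy)$ by (2.4). On any compact subset of $\mathbb H_h$, for small $r$, (H) and (2.1) give
$$\|\Delta_h^mFv_r\|_{L^p}\le Cc^{-1}M\Gamma|Fh|^s,\qquad \|\Delta_h^mF\zeta_r\|_{L^p}\le Cc^{-1}M\Gamma|Fh|^{s-1}.$$
Weak lower semicontinuity gives (3.2). ∎

**Lemma 5.** *Put $\Lambda=\Gamma^{2/(2s-1)}$. Then $|F^{-1}|\le C\Lambda$ and $|F|\le C\Lambda^2$, where $C$ depends only on $D,s,p,m$ and $M/\delta$.*

*Proof.* Fix a real $\phi\in C_c^\infty(\{y_3>0\})$ with $\int\phi^2=1$, and real orthogonal unit vectors $\xi$ and $Z_0$. Apply Proposition 4 to $A=\phi(y/R)e^{i\xi\cdot y}Z_0$. Let $V_R$ and $Z_R$ be the images of $v$ and $\zeta$ under the average
$$f\mapsto R^{-3}\int\phi(y/R)e^{-i\xi\cdot y}f(y)\,dy .$$
We have $\|v(t)\|_{L^2}\le C_TR^{3/2}$. So $V_R$ is bounded for $t\le T$. Up to errors $O(1/R)$, the average turns $\nabla$ into $i\xi$ and translation by a fixed $h$ into multiplication by $e^{i\xi\cdot h}$. As $R\to\infty$, the pair $(V_R,Z_R)$ therefore converges to the solution of
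$$\xi\cdot V=0,\qquad Z=i\xi\times gV,\qquad \dot Z=i(b\cdot\xi)V,\qquad Z(0)=Z_0.$$

The average has norm $O(R^{-3/p})$ on $L^p$, while $\|A\|_{W^{m+1,p}}\le CR^{3/p}$. So (3.2) gives
$$|e^{i\xi\cdot h}-1|^m|FZ|\le C\Gamma|Fh|^{s-1}.$$
Put $k=F^{-T}\xi$ and take $h=\pi F^{-1}k/|k|^2$. Then $|FZ|\le C\Gamma|k|^{1-s}$.

On the real plane $\xi^\perp$, the map $\mathsf TV=\xi\times gV$ is a positive symmetric map followed by a rotation through a right angle. Thus $\mathsf T^{-1}$ has trace zero, and the equation $\dot Z=(b\cdot\xi)\mathsf T^{-1}Z$ preserves area. Take two solutions with orthonormal initial values and $Z^1\times Z^2=\xi$. By (2.4),
$$|k|=|FZ^1\times FZ^2|\le C\Gamma^2|k|^{2-2s}.$$
Hence $|F^{-T}\xi|\le C\Lambda$ for every unit $\xi$. The bound on $F$ follows from (2.4). ∎

## 4. A wall parallel to the axis: Theorem 1 for $p<\infty$

Let $D$ be bounded and assume (H).

### Choice of the particle

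Since $B_0=\operatorname{curl}(u_0+\Omega\times x)$, its flux through each component of $\partial D$ vanishes. So $B_0(a)\cdot n(a)=0$ at some $a\in\partial D$.

We may assume $B_0(a)\ne0$. Otherwise, let $d$ be a smooth function equal to the distance to $\partial D$ near the boundary, and let $e$ be a unit tangent vector at $a$. The field $\operatorname{curl}(d^2e/2)$ is smooth and admissible, and its curl at $a$ is $-e$. Adding a small multiple of it to $u_0$ preserves (H), with $\delta/2$ and $2M$ in place of $\delta$ and $M$.

Choose the coordinates of Section 3 so that $b=|b|e_1\ne0$.

### Wall modes

Write $y=(y',z)$ with $y'\in\mathbb R^2$. For $\kappa\in\mathbb R^2\setminus\{0\}$ put $\nabla_\kappa=(i\kappa_1,i\kappa_2,\partial_z)$. For a positive symmetric matrix $g$ with $\det g=1$, consider the system
$$\nabla_\kappa\times(gV)=Z,\qquad \nabla_\kappa\cdot V=0\quad(z>0),\qquad V_3(0)=0. \tag{4.1}$$

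**Lemma 6.** *System (4.1) has at most one solution in $L^2(0,\infty)$, and at most one in $L^\infty(0,\infty)$. If $Z$ is bounded and continuous and $\nabla_\kappa\cdot Z=0$, it has a bounded $C^1$ solution $V=\mathsf K_{g,\kappa}Z$. The operator $\mathsf K_{g,\kappa}$ has an integral kernel that is continuous in $(g,\kappa)$ for $z\ne z'$ and is bounded by $Ce^{-c|z-z'|}$, locally uniformly in $(g,\kappa)$.*

*Proof.* Write $g=G^TG$, with $G$ upper triangular with positive diagonal. The change of variables $x=Gy$ preserves $\mathbb H$ and the class of fields of the form $e^{i\kappa\cdot y'}V(z)$, with a new $\kappa\neq0$. By (2.4), it reduces the problem to $g=I$.

If $Z=0$, then $V=\nabla_\kappa q$ with $q''=|\kappa|^2q$ and $q'(0)=0$. So $q$ is a multiple of $\cosh|\kappa|z$, which proves uniqueness.

For existence put
$$\Psi_j(z)=\int_0^\infty\frac{e^{-|\kappa||z-z'|}\mp e^{-|\kappa|(z+z')}}{2|\kappa|}\,Z_j(z')\,dz',$$
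with the minus sign for $j=1,2$ and the plus sign for $j=3$. Then $(|\kappa|^2-\partial_z^2)\Psi=Z$. The function $\nabla_\kappa\cdot\Psi$ is bounded, solves the homogeneous equation and vanishes at $0$. It is therefore zero, and $V=\nabla_\kappa\times\Psi$ solves (4.1). The statements about the kernel follow from the formula. ∎

**Lemma 7.** *For each $\kappa$ with $1\le|\kappa|\le2$ there are $V(t,z)$ and $Z(t,z)$ that solve (4.1) with $g=g(t)$ and satisfy*
$$\partial_tZ=i|b|\kappa_1V,\qquad Z_3(t,0)=i|\kappa|^2. \tag{4.2}$$
*The field $Z(0,\cdot)$ is smooth with bounded support. If $h=(h',0)$ and $\kappa\cdot h'=\pi$, then*
$$\|FV(t)\|_{L^p}\le C\Gamma|Fh|^s,\qquad \|FZ(t)\|_{L^p}\le C\Gamma|Fh|^{s-1}. \tag{4.3}$$
*For some $\alpha>0$, $V(t)$ is bounded in $C^{1,\alpha}\cap W^{1,p}(0,\infty)$, locally uniformly in $t$. If $\gamma=0$, this bound is uniform in $t\ge0$ and in $\kappa$.*

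*Proof.* Take a real $\phi\in C_c^\infty(\mathbb R^2)$ with $\int\phi^2=1$, and $\theta\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$. Apply Proposition 4 to
$$A=\phi(y'/R)\,e^{i\kappa\cdot y'}\,z\theta(z)\,(\kappa_1,\kappa_2,0).$$
Let $V_R$ and $Z_R$ be the images of $v$ and $\zeta$ under
$$f\mapsto R^{-2}\int\phi(y'/R)e^{-i\kappa\cdot y'}f(y',z)\,dy'.$$
Since $\|v(t)\|_{L^2}\le C_TR$, the fields $V_R(t)$ are bounded in $L^2(\mathbb R)$. As in Lemma 5, the average turns $\nabla$ into $\nabla_\kappa$ and a horizontal translation into multiplication by $e^{i\kappa\cdot h'}$. The errors tend to zero as distributions in $z$, uniformly for $t\le T$.

By (3.1), $Z_R$ is equicontinuous in time as a distribution. A subsequence converges to some $Z(t)$ for every $t$. Any weak limit point $V$ of $V_R(t)$ vanishes for $z<0$ and satisfies $\nabla_\kappa\cdot V=0$ on $\mathbb R$. Hence $V_3\in H^1(\mathbb R)$ and $V_3(0)=0$, so $V$ solves (4.1). By uniqueness, $V_R(t)$ converges weakly, and its limit $V(t)$ is weakly continuous in $t$.

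Equation (3.1) gives the first equation in (4.2). The initial value is
$$Z(0)=\nabla_\kappa\times\big((z\theta)'\kappa^\perp\big),\qquad \kappa^\perp=(-\kappa_2,\kappa_1,0),$$
so $Z_3(0,0)=i|\kappa|^2$.

The average has norm $O(R^{-2/p})$ from $L^p(\mathbb H)$ to $L^p(0,\infty)$, and $\|A\|_{W^{m+1,p}}\le CR^{2/p}$. So (3.2) with $h=(h',0)$ gives (4.3). With $h=\lambda e_3$, $\lambda>0$, it gives
$$\|\Delta_\lambda^mFV\|_{L^p(0,\infty)}\le C\Gamma|F|^s\lambda^s .$$
Together with Lemma 5, these estimates bound $V(t)$ in the Besov space $B^s_{p,\infty}(0,\infty)$. This space embeds in $C^{1,\alpha}\cap W^{1,p}$ because $s>1+1/p$.

All the equations now hold pointwise up to $z=0$. In particular $\partial_tZ_3(t,0)=i|b|\kappa_1V_3(t,0)=0$. ∎

### The conservation law

**Lemma 8.** *Put*
$$W=gV,\qquad \rho=\operatorname{Im}(Z_2\overline{Z_1}),\qquad j=\tfrac12|FV|^2-\operatorname{Re}(W_3\overline{V_3}).$$
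*Then*
$$\partial_t\rho+|b|\kappa_1\,\partial_zj=0,\qquad j(t,0)\ge\frac1{2|F(t)|^2}. \tag{4.4}$$

*Proof.* By (4.2),
$$\partial_t\rho=|b|\kappa_1\operatorname{Re}(Z_1\overline{V_2}-Z_2\overline{V_1}).$$
By (4.1), with primes denoting $\partial_z$,
$$Z_1=i\kappa_2W_3-W_2',\qquad Z_2=W_1'-i\kappa_1W_3,\qquad i\kappa_1\overline{V_1}+i\kappa_2\overline{V_2}=\overline{V_3'}.$$
Therefore
$$Z_1\overline{V_2}-Z_2\overline{V_1}=W_3\overline{V_3'}-W_1'\overline{V_1}-W_2'\overline{V_2}=(W_3\overline{V_3})'-W'\cdot\overline V.$$
The matrix $g$ is symmetric and independent of $z$, so $\operatorname{Re}(W'\cdot\overline V)=\frac12(|FV|^2)'$. This proves the identity.

At $z=0$ we have $j=\frac12|FV|^2$ and
$$i|\kappa|^2=Z_3=iW\cdot\kappa^\perp=i\,FV\cdot F\kappa^\perp .$$
Hence $|FV(t,0)|\ge|\kappa|/|F|\ge1/|F|$. ∎

### Proof of Theorem 1 for $p=2$

Let $T\ge1$ and write $\Lambda=\Lambda(T)$. Recall that $\Gamma(T)^2=\Lambda^{2s-1}$. Take $\kappa=(1,\pm1)$ and integrate (4.4) over $(0,T)\times(0,\infty)$. By Lemma 5, for both signs,
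$$cT\Lambda^{-4}\le\|Z(T)\|_{L^2}^2+\|Z(0)\|_{L^2}^2 .$$

Let $e=(e',0)$ be a horizontal unit vector that minimizes $|F(T)e|$. Then
$$|F(T)e|^2\le|F(T)e_1\times F(T)e_2|=|F(T)^{-T}e_3|\le C\Lambda.$$
For one of the two signs, $|\kappa\cdot e'|\ge1$. For that sign, (4.3) with $h=\pi e/(\kappa\cdot e')$ gives
$$\|Z(T)\|_{L^2}^2\le C\Lambda^2\,\Gamma(T)^2\,\Lambda^{s-1}=C\Lambda^{3s}.$$
Thus
$$T\le C\Lambda^{3s+4}=C(1+T)^{\gamma(6s+8)/(2s-1)}.$$
The exponent is less than $1$, so this fails for large $T$. ∎

### Proof of Theorem 1 for $2<p<\infty$

Take $\kappa=(1,0)$ and $h=\pi e_1$. For $t\le T$ we have
$$|Fh|\le C\Lambda^2,\qquad |\rho|\le C\Lambda^2|FZ|^2,\qquad |j|\le C\Lambda^3|FV|^2 .$$
So (4.3) gives $\|\rho(t)\|_{L^{p/2}}+\|j(t)\|_{L^{p/2}}\le C\Lambda^{6s+2}$. By (4.4),
$$\frac d{dt}\int_0^T\Big(1-\frac zT\Big)\rho\,dz=|b|\Big(j(t,0)-\frac1T\int_0^Tj\,dz\Big).$$
Integrate over $0\le t\le T$ and apply Hölder's inequality in $z$. The result is
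$$cT\Lambda^{-4}\le CT^{1-2/p}\Lambda^{6s+2}.$$
Thus $T^{2/p}\le C(1+T)^{12\gamma(s+1)/(2s-1)}$, which fails for large $T$. ∎

## 5. Theorem 1 for Hölder spaces

For $p=\infty$, the quantity $\rho$ could spread to infinity with bounded amplitude, so Lemma 8 does not suffice. We use the Taylor–Proudman limit $\kappa_1\to0$ instead.

Here $\gamma=0$. By Lemma 5, $g(t)$ stays in a compact set $\mathcal K$ of positive symmetric matrices with determinant one.

**Step 1: intervals on which the strain has constant statistics.** We claim that there are $t_n\ge0$, $T_n\to\infty$ and a probability measure $\nu$ on $\mathcal K$ such that
$$\int_0^1f\big(\tau,g(t_n+T_n\tau)\big)\,d\tau\longrightarrow\int_0^1\!\!\int_{\mathcal K}f(\tau,g)\,d\nu(g)\,d\tau\qquad\text{for all }f\in C([0,1]\times\mathcal K). \tag{5.1}$$

Along a sequence $N\to\infty$, the measures $d\tau\,\delta_{g(N\tau)}$ on $[0,1]\times\mathcal K$ converge weakly to a measure $d\tau\,\nu_\tau$. Let $\tau_0\in(0,1)$ be a Lebesgue point of $\tau\mapsto\int f\,d\nu_\tau$ for every $f$ in a countable dense subset of $C(\mathcal K)$. Put $\nu=\nu_{\tau_0}$.

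Then (5.1) holds for the intervals $[N\tau_0,N(\tau_0+\epsilon)]$ when first $N\to\infty$ and then $\epsilon\to0$. A diagonal choice proves the claim.

**Step 2: a vorticity whose mean velocity vanishes.** Fix $L\ge1$. For large $n$, take the solution of Lemma 7 with $\kappa^n=(L/T_n,1)$, and set $Z^n(\tau)=Z(t_n+T_n\tau)$. By Lemma 6,
$$\partial_\tau Z^n=i|b|L\,\mathsf K_{g(t_n+T_n\tau),\kappa^n}Z^n .$$
The fields $Z^n(\tau)$ are bounded in $C^\alpha[0,\infty)$, independently of $n$, $\tau$ and $L$. For fixed $L$ they are uniformly Lipschitz in $\tau$. So a subsequence converges locally uniformly to some $Z^\infty$.

Write $\kappa^0=(0,1)$ and $\mathsf K_g=\mathsf K_{g,\kappa^0}$. For each fixed $z$, the kernel bounds and (5.1) allow us to pass to the limit:
$$Z^\infty(1)-Z^\infty(0)=i|b|L\int_{\mathcal K}\mathsf K_gZ_L\,d\nu(g),\qquad Z_L:=\int_0^1Z^\infty(\tau)\,d\tau .$$
The left side is bounded independently of $L$. Divide by $L$ and let $L\to\infty$ along a sequence for which $Z_L$ converges locally uniformly. The limit $Z^*$ is bounded and continuous, and
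$$\nabla_{\kappa^0}\cdot Z^*=0,\qquad Z^*_3(0)=i,\qquad \int_{\mathcal K}V^g\,d\nu=0,\quad\text{where }V^g=\mathsf K_gZ^*. \tag{5.2}$$

**Step 3: positivity.** Put $W^*=\int gV^g\,d\nu$. Both $gV^g$ and $W^*$ have curl $Z^*$. Hence
$$gV^g-W^*=\nabla_{\kappa^0}q^g,\qquad q^g=-i(gV^g-W^*)_2 .$$
Define
$$\Phi(z)=\int_{\mathcal K}q^g\,\overline{V_3^g}\,d\nu .$$
This function is bounded, and $\Phi(0)=0$. Using $\nabla_{\kappa^0}\cdot V^g=0$ and then (5.2), we get
$$\Phi'=\int_{\mathcal K}(gV^g-W^*)\cdot\overline{V^g}\,d\nu=\int_{\mathcal K}gV^g\cdot\overline{V^g}\,d\nu\ge c\int_{\mathcal K}|V^g|^2\,d\nu\ge c'|\Phi|.$$
The last inequality is Cauchy–Schwarz.

So $\Phi$ is real and nondecreasing, and it grows exponentially unless it vanishes identically. Since it is bounded, $\Phi\equiv0$. Then $V^g\equiv0$ for $\nu$-almost every $g$, and so $Z^*=0$. This contradicts $Z_3^*(0)=i$, and Theorem 1 is proved. ∎

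## 6. The torus: proof of Theorem 2

The main step shows that Taylor columns at all small scales are incompatible with bounded deformation.

**Proposition 9.** *Let $u$ be a global solution that is bounded in $C^{1,\alpha}(\mathbb T^3)$. Suppose that on some ball $Q$, in positively oriented Euclidean coordinates,*
$$B_0(a)=\beta(a_1)e_3,\qquad \beta(a_1)=\beta_0+\epsilon\sum_{l\ge0}2^{-l\alpha}\cos(2^la_1),\qquad \epsilon>0,\quad\inf\beta>0. \tag{6.1}$$
*Then $\sup_{t\ge0}\|\nabla X(t)\|_{L^\infty}=\infty$.*

*Proof.* Suppose that $|\nabla X|\le K$ for all time. Lift $u$ and $X$ to $\mathbb R^3$. By (1.2), $\partial_3X=B(t,X)/\beta$ on $Q$. This gives the Taylor–Proudman estimate
$$\sup_{t\ge0}\|\partial_3X(t)\|_{C^\alpha(Q)}<\infty. \tag{6.2}$$

**Step 1: notation.** Fix nonnegative $\chi\in C_c^\infty(Q)$ and $\phi\in C_c^\infty(\{|y|<1\})$, both with integral one. Let $R$ be large, let $r\in2^{-\mathbb N}$ be small depending on $R$, and let $a\in\operatorname{supp}\chi$. Constants in $O(\cdot)$ are independent of $t,a,r,R$. Constants in $O_R(\cdot)$ may depend on $R$.

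For a function $f$ of $y$ set
$$[f]=\frac1{4R^3}\int\phi(y/R)\,e^{-iy_1}\,\Delta_{\pi e_1}^2f(y)\,dy .$$
This functional annihilates affine functions, and $[e^{iy_1}]=1$. Put $\phi_r=r^{-3}\phi(\cdot/r)$ and $S=\nabla u(t,X(t,a))$. Define
$$Y(y)=\frac{X(t,a+ry)-X(t,a)}r,\qquad \eta=[Y],\qquad F_r=(\phi_r*\nabla X)(t,a),$$
$$U(x)=r^{-1-\alpha}\big(u(t,X(t,a)+rx)-u(t,X(t,a))-rSx\big).$$
Then $\operatorname{div}U=0$, $U(0)=0$ and $\nabla U(0)=0$. The $C^\alpha$ seminorm of $\nabla U$ on $\mathbb R^3$ is $O(1)$. By (6.2),
$$r^{1-\alpha}\big(|\partial_{a_3}F_r|+|\partial_{a_3}\eta|\big)=O(1). \tag{6.3}$$

Let $\mathcal G=\{G:\det G=1,\ |G|\le K\}$. Measure the distance of $X$ from an affine map by
$$\mathcal E(t,a)=\min_{G\in\mathcal G}\Big(|F_r-G|+\sup_{|y|\le R+2\pi}|Y(y)-Gy|\Big).$$
Below, $G$ denotes a minimizer and $g=G^TG$. Note that $|\eta|\le\mathcal E=O_R(1)$.

**Step 2: the flow is nearly affine on average.** We claim that there is a sequence $T_n\to\infty$ such that, for every $R$,
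$$\lim_{r\to0}\ \lim_{n\to\infty}\frac1{T_n}\int_0^{T_n}\!\!\int\chi\,\mathcal E^\alpha\,da\,dt=0. \tag{6.4}$$

The maps $X(t,\cdot)-X(t,0)$ belong to the set $\mathcal M$ of $K$-Lipschitz maps that fix $0$ and have Jacobian $1$ almost everywhere. This set is compact for locally uniform convergence, by Arzelà–Ascoli and the weak continuity of Jacobians. Choose $T_n$ so that the time averages of the corresponding Dirac masses converge to a probability measure $\mathbb P$ on $\mathcal M$.

For fixed $r$ and $R$, the quantity $\int\chi\mathcal E^\alpha\,da$ is a continuous function on $\mathcal M$. So the inner limit in (6.4) is its integral against $\mathbb P$. For each map in $\mathcal M$, Rademacher's theorem gives $\mathcal E\to0$ as $r\to0$, for almost every $a$. Dominated convergence proves (6.4).

**Step 3: a bounded observable.** Let
$$J=\det(F_re_1,\ \eta,\ F_re_3).$$
The flow equation gives
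$$\partial_tF_r=SF_r+O(r^\alpha),\qquad \partial_t\eta=S\eta+r^\alpha[U\circ Y].$$
Since $\operatorname{tr}S=0$, the terms containing $S$ cancel in $\partial_tJ$. Put $v(y)=G^{-1}U(Gy)$ and $V=[v]$. Then
$$r^{-\alpha}\partial_tJ=\det(Ge_1,GV,Ge_3)+O_R(\mathcal E)=V_2+O_R(\mathcal E). \tag{6.5}$$

The field $\Delta^2_{\pi e_1}v$ is $O(1)$ on all of $\mathbb R^3$. Integration by parts therefore gives $[\partial_kv]=i\delta_{k1}V+O(1/R)$. Put
$$Z=[\operatorname{curl}(gv)]=G^{-1}[(\operatorname{curl}U)\circ G].$$
Up to errors $O(1/R)$, we have
$$V_1=Z_1=0,\qquad Z_3=i(g_{22}V_2+g_{23}V_3),\qquad Z_2=-i(g_{23}V_2+g_{33}V_3).$$
Solving for $V_2$ yields
$$iV_2=\ell(G)\cdot GZ+O(1/R),\qquad \ell(G)=\frac{Ge_3}{|Ge_2\times Ge_3|^2}. \tag{6.6}$$
On $\mathcal G$ we have $\ell(G)\cdot Ge_3\ge K^{-2}$. Extend $\ell$ from $\mathcal G$ to a smooth compactly supported function of all matrices.

**Step 4: the vorticity.** We have $GZ=[(\operatorname{curl}U)\circ Y]+O(\mathcal E^\alpha)$. Put
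$$\beta_r(y_1)=r^{-\alpha}\big(\beta(a_1+ry_1)-\beta(a_1)\big).$$
By (1.2),
$$[(\operatorname{curl}U)\circ Y]=r^{-\alpha}\big[(\beta\,\partial_3X)(a+r\,\cdot)\big]=r^{1-\alpha}\beta(a_1)\,\partial_{a_3}\eta+[\beta_r\,\partial_{y_3}Y].$$
The function $\beta_r$ is independent of $y_3$. Integrating by parts in $y_3$ in the term containing $Y-Gy$, we get
$$[\beta_r\,\partial_{y_3}Y]=[\beta_r]\,Ge_3+O_R(\mathcal E).$$

Since $r$ is dyadic,
$$[\beta_r]=\tfrac\epsilon2e^{ia_1/r}+O(1/R).$$
Indeed, the frequency $+1$ gives the main term. Every other frequency $\pm2^k$ lies at distance at least $1/2$ from $1$. It contributes $O\big(R^{-1}2^{-k\alpha}\min(1,4^k)\big)$, which is summable over $k\in\mathbb Z$.

Combine these formulas with (6.5) and (6.6). By (6.3), we may replace $\ell(G)$ by $\ell(F_r)$ in the term containing $\partial_{a_3}\eta$, at a cost $O(\mathcal E)$. We obtain the pointwise inequality
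$$\operatorname{Re}\Big\{e^{-ia_1/r}\Big(ir^{-\alpha}\partial_tJ-r^{1-\alpha}\beta(a_1)\,\ell(F_r)\cdot\partial_{a_3}\eta\Big)\Big\}\ge\frac\epsilon{2K^2}-\frac CR-C_R\,\mathcal E^\alpha. \tag{6.7}$$

**Step 5: averaging.** Fix $R$ so that $C/R\le\epsilon/(4K^2)$. Multiply (6.7) by $\chi(a)$, integrate in $a$, and average over $0\le t\le T_n$.

The term containing $\partial_tJ$ tends to zero as $n\to\infty$, because $J$ is bounded. In the second term, integrate by parts in $a_3$. The factors $e^{-ia_1/r}$ and $\beta(a_1)$ do not depend on $a_3$, and
$$r^{1-\alpha}\big|\partial_{a_3}\big(\chi\,\ell(F_r)\big)\big|\le C\chi+Cr^{1-\alpha}|\nabla\chi|$$
by (6.3). Since $|\eta|\le\mathcal E=O_R(1)$, we conclude that
$$\frac\epsilon{4K^2}\le C_R\,r^{1-\alpha}+C_R\lim_{n\to\infty}\frac1{T_n}\int_0^{T_n}\!\!\int\chi\,\mathcal E^\alpha\,da\,dt .$$
Letting $r\to0$ contradicts (6.4). ∎

**Proof of Theorem 2.** Take $s=1+\alpha$, $p=\infty$ and $\gamma=0$. By Lemma 3, it suffices to show that no $E_M$ contains a ball of $c^{1,\alpha}$. Suppose that $E_M$ contains the ball of radius $2\delta$ about $u_*$. After shrinking the ball, we may assume that $u_*$ is smooth and that its total vorticity is nonzero at some point. Choose coordinates in which this point is $0$ and the total vorticity there is $\beta_0e_3$, with $\beta_0>0$.

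Hypothesis (H) holds, with the same constants, at every datum in the ball of radius $\delta$. Lemma 5 gives a single bound $|\nabla X|\le K$ for all these data, all particles and all times.

Now let $u_0$ be any divergence-free field in the full space $C^{1,\alpha}$ with $\|u_0-u_*\|_{C^{1,\alpha}}<\delta$. The smooth fields $u_*+\phi_r*(u_0-u_*)$ lie in the ball of radius $\delta$ and converge to $u_0$ in $L^2$. By Lemma 3, $u_0\in E_M$, and its flow also satisfies $|\nabla X|\le K$.

It remains to find such a $u_0$ that satisfies (6.1). Near $0$, the difference between $u_*$ and its first-order Taylor polynomial is divergence free and $O(|x|^2)$. By the Poincaré lemma it equals $\operatorname{curl}\Psi$, with $\Psi$ smooth and $O(|x|^3)$. Let $\theta\in C_c^\infty(\mathbb R^3)$ equal $1$ near $0$, and set
$$u_0=u_*-\operatorname{curl}\big(\theta(x/\lambda)\Psi\big)+\epsilon\operatorname{curl}\Big(\theta(x/\lambda)\sum_{l\ge0}2^{-l(2+\alpha)}\cos(2^lx_1)\,e_3\Big).$$
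In $C^{1,\alpha}$, the first correction has norm $O(\lambda^{1-\alpha})$ and the second has norm at most $C_\lambda\epsilon$. Choose $\lambda$ small, and then $\epsilon$ small. Then $\|u_0-u_*\|_{C^{1,\alpha}}<\delta$, and (6.1) holds near $0$. This contradicts Proposition 9. ∎
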